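\documentclass[11pt]{article}
\usepackage{amsthm,amsmath,amssymb}
\usepackage[margin=30mm]{geometry}
\usepackage{enumitem}
\usepackage{hyperref}

\def\CC{\mathbb{C}}
\def\QQ{\mathbb{Q}}
\def\RR{\mathbb{R}}
\def\ZZ{\mathbb{Z}}
\def\SS{\mathbb{S}}
\def\CP{\mathbb{CP}}
\DeclareMathOperator{\PU}{PU}
\DeclareMathOperator{\CAT}{CAT}
\DeclareMathOperator{\Min}{Min}
\DeclareMathOperator{\St}{St}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{rem}[thm]{Remark}

\begin{document}

\title{Cauchy-Riemann Structures and Nonpositive Curvature\\ in Higher Dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Many hyperbolic $3$--manifolds carry spherical Cauchy-Riemann (CR) structures, and further examples appear once branching is allowed. We prove that closed examples of this kind exist in no other dimension. On a closed strictly pseudoconvex CR manifold of dimension $2n-1\geq 5$, every homology class of degree greater than $n$ has zero Gromov norm, and is killed rationally by every map to a closed nonpositively curved manifold. The bound on the degree is sharp. Hence a closed manifold of dimension at least five that is nonpositively curved, or has positive simplicial volume, carries no strictly pseudoconvex CR structure and no branched spherical one. We also show that closed CR manifolds in these dimensions have zero minimal volume entropy, and that the aspherical ones have no $L^2$--homology.
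\end{abstract}

\section{Introduction}
\label{sec:introduction}

A \emph{Cauchy-Riemann structure} (CR structure) is the geometry that a real hypersurface inherits from a complex manifold. It is \emph{strictly pseudoconvex} when its Levi form is definite, and \emph{spherical} when it is locally isomorphic to the unit sphere of $\CC^n$. A spherical structure is thus a $(\PU(n,1),\SS^{2n-1})$--structure in the sense of Ehresmann and Thurston. The basic examples are the manifolds at infinity of complex hyperbolic manifolds~\cite{BurnsShnider}.

The first question about a geometry is which manifolds carry it, and real hyperbolic manifolds are the main test case. In dimension three, Goldman found closed manifolds with no spherical CR structure~\cite{Goldman}, while Schwartz constructed such structures on the Whitehead link complement and on closed hyperbolic manifolds~\cite{Schwartz03,Schwartz07}. More hyperbolic examples have followed (see for instance~\cite{DerauxFalbel,MaXie}). Falbel, who pointed out that it is unknown which hyperbolic manifolds occur, enlarged the supply by allowing the charts to branch~\cite{Falbel,FalbelWang}. Casella then showed that every hyperbolic once-punctured torus bundle has a branched structure~\cite{Casella}.

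In dimension $2n-1\geq5$ there is no obstruction coming from contact topology beyond the homotopical one~\cite{BEM}. However, a closed strictly pseudoconvex CR manifold now bounds a Stein space with isolated singularities~\cite{BdM,HL}. When this space is smooth, Morse theory puts strong restrictions on the boundary~\cite{AF,BCS}; for instance, it cannot be aspherical. With singularities, aspherical boundaries do occur, and the known restrictions are cohomological. Building on Durfee and Hain~\cite{DurfeeHain}, Bungart proved that rational cup products of classes of degree between $1$ and $n-2$ vanish in degrees greater than $n$~\cite{Bungart}. Popescu-Pampu gave a topological proof~\cite{PP}, and Takeuchi found related constraints on Chern classes~\cite{Takeuchi}. The cup product criterion excludes tori, but it needs cohomology in low degrees, and so it does not decide the case of a general hyperbolic manifold.

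In this paper we settle that case. The obstruction needs no assumption on cohomology, and it applies to all strictly pseudoconvex structures, spherical or not. From now on, \emph{CR manifold} means strictly pseudoconvex CR manifold. Our results are collected in the following statement.

\begin{thm}
\label{thm:intro}
Let $M$ be a closed connected manifold of dimension $2n-1\geq5$, endowed with a CR structure or with a branched spherical CR structure. Then:
\begin{enumerate}[label=\textnormal{(\arabic*)}]
\item every class in $H_k(M;\RR)$ with $k>n$ has zero Gromov norm;
\item every map from $M$ to a closed nonpositively curved manifold, of any dimension, is zero on $H_k(M;\QQ)$ for $k>n$;
\item $M$ has an open cover of multiplicity at most $\dim M$ by sets whose fundamental groups have abelian image in $\pi_1(M)$.
\end{enumerate}
In particular, a closed manifold of dimension at least five which is nonpositively curved, or has positive simplicial volume, admits neither kind of structure. For every $n\geq3$, both \textnormal{(1)} and \textnormal{(2)} can fail in degree $k=n$.
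\end{thm}

Following Popescu-Pampu~\cite{PP}, we join $M$ by a cobordism to the links of the singularities of its filling, and we apply a theorem of Goresky and MacPherson~\cite{GM} to those links. This cobordism has the same fundamental group as $M$, so coarse invariants can be moved across it. On a link we prove two facts. First, homology classes of high degree are tubes around cycles of the exceptional divisor, and tubes have zero norm. In top degree, a similar covering argument was used by Belegradek and Hruska for hyperplane arrangements~\cite{BelegradekHruska}. Second, the meridians of the exceptional divisor cannot translate a nonpositively curved space. The comparison of translation lengths used for this is familiar from graph manifolds and Dehn twists~\cite{KapovichLeeb,BuyaloSvetlov,Bridson}; here it is played against the negativity of the exceptional divisor.

Theorem~\ref{thm:intro} is false in dimension three, and we obtain nothing new there. In particular, we do not decide whether the branching in the structures of Falbel and Casella can be removed.

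Sections~\ref{sec:norm} and~\ref{sec:CR} fix notation and state the results that we quote. In \S\ref{subsec:branched} we also reduce branched structures to unbranched ones. Links of singularities are studied in \S\ref{sec:links}. Section~\ref{sec:closed} contains the proof of the three assertions of Theorem~\ref{thm:intro}, preceded by the model case of circle bundles. Consequences, and examples showing sharpness, are given in \S\ref{sec:properties}.

\section{Gromov norm and nonpositive curvature}
\label{sec:norm}

The \emph{Gromov norm} $\|\alpha\|$ of a class $\alpha\in H_k(Y;\RR)$ is the infimum of $\sum|a_i|$ over all singular cycles $\sum a_i\sigma_i$ representing $\alpha$. It is a seminorm, and continuous maps do not increase it. The \emph{simplicial volume} of a closed oriented manifold is the norm of its fundamental class.

The \emph{multiplicity} of a cover is the largest number of its members having a common point. We call a subset $U\subset Y$ \emph{abelian in $Y$} if the image of $\pi_1(U,x)\to\pi_1(Y,x)$ is finitely generated abelian for all $x\in U$. This property passes to subsets of $U$. A cover is \emph{abelian} if all its members are. The next lemma is the homological form of Gromov's mapping and vanishing theorems.

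\begin{lem}[\cite{Gromov}, \S3.1; see also~\cite{Ivanov}]
\label{lem:gromov}
\leavevmode
\begin{enumerate}[label=\textnormal{(\alph*)}]
\item A map between connected manifolds that induces an isomorphism of fundamental groups preserves the Gromov norm.
\item If a manifold $Y$, not necessarily compact, has an abelian open cover of multiplicity at most $k$, then every class in $H_k(Y;\RR)$ has zero norm.
\end{enumerate}
\end{lem}

The \emph{translation length} of an isometry $g$ of a metric space is $|g|:=\inf_x d(x,gx)$. It is invariant under conjugation. The isometry is \emph{semisimple} if the set $\Min(g)$ where the infimum is attained is non-empty. The fundamental group of a closed nonpositively curved manifold is torsion-free, and it acts properly by semisimple isometries on the universal cover, which is a complete $\CAT(0)$ space.

\begin{lem}
\label{lem:central}
Let a group $G$ act by semisimple isometries on a complete $\CAT(0)$ space, and let $\gamma\in G$ be central. Then there is a homomorphism $\tau:G\to\RR$ such that $\tau(\gamma)=|\gamma|$ and $|\tau(g)|\leq|g|$ for all $g\in G$.
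\end{lem}

\begin{proof}
If $|\gamma|=0$, take $\tau=0$. Otherwise, by~\cite[II.6.8]{BH}, the closed convex set $\Min(\gamma)$ splits as $Y\times\RR$, with $\gamma(y,t)=(y,t+|\gamma|)$. Moreover, every $g\in G$ preserves it and acts as $g(y,t)=(g'y,t+\tau(g))$. The map $\tau$ is a homomorphism. The translation length of $g$ can be computed on any non-empty invariant closed convex set~\cite[II.6.2]{BH}, hence it is at least $|\tau(g)|$.
\end{proof}

\section{CR manifolds and their fillings}
\label{sec:CR}

A CR structure on a smooth manifold $M$ of dimension $2n-1$ is a subbundle $T^{1,0}M\subset TM\otimes\CC$ of rank $n-1$, closed under Lie brackets and meeting its conjugate trivially. We require that the Levi form $(v,w)\mapsto i[v,\overline w]$, with values in the quotient line bundle, be definite. This makes $M$ orientable.

\subsection{Links and resolutions}
\label{subsec:resolutions}

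Let $p$ be a smooth point or an isolated singular point of a normal complex space $X$ of dimension $n\geq2$. Embed a neighbourhood of $p$ in an affine space, and let $r$ be the squared distance from $p$. For small $\epsilon$, the set $B:=\{r\leq\epsilon\}$ is a cone over the closed connected manifold $L:=\{r=\epsilon\}$, called the \emph{link} of $p$.

By Hironaka's theorem~\cite{Hironaka}, there is a \emph{resolution} $\varpi:N\to B$ with the following properties. The space $N$ is a compact complex manifold with boundary, embedded in $B\times\CP^m$ for some $m$, and $\varpi$ is the first projection. It is an isomorphism over $B\setminus\{p\}$. The fibre $E:=\varpi^{-1}(p)$ is a divisor with smooth components $E_i$ and normal crossings. Thus $\partial N=L$ and
$$
N\setminus E\cong L\times(0,\epsilon].
$$
A \emph{meridian} of $E_i$ is the boundary of a small disc that meets $E$ once, transversally, at a point of $E_i$ only. It defines a conjugacy class in $\pi_1(N\setminus E)=\pi_1(L)$. The map $\pi_1(L)\to\pi_1(N)$ is onto, and its kernel is normally generated by the meridians.

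The following consequence of the decomposition theorem is due to Goresky and MacPherson. We quote it as stated in~\cite[\S2]{PP}.

\begin{thm}[\cite{GM}]
\label{thm:GM}
The map $H_k(L;\QQ)\to H_k(N;\QQ)$ is zero for all $k\geq n$.
\end{thm}

\subsection{The cobordism}
\label{subsec:cobordism}

\begin{thm}[\cite{BdM,HL}]
\label{thm:filling}
A closed connected CR manifold of dimension $2n-1\geq5$ is diffeomorphic to the boundary of a compact normal Stein space of dimension $n$, with finitely many singular points.
\end{thm}

Here a compact Stein space is a sublevel set of a strictly plurisubharmonic exhaustion function, whose boundary is a regular level disjoint from the singularities. The next construction is the one used in~\cite{PP}.

\begin{lem}
\label{lem:cobordism}
Let $M$ be a closed connected CR manifold of dimension $2n-1\geq5$. There is a compact connected manifold $W$ with boundary $M\sqcup L$, where $L=L_1\sqcup\dots\sqcup L_s$ is a union of links as in \S\ref{subsec:resolutions}, such that:
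\begin{enumerate}[label=\textnormal{(\alph*)}]
\item $W$ is homotopy equivalent, relative to $L$, to a space obtained from $L$ by attaching finitely many cells of dimension at most $n$;
\item the inclusion induces an isomorphism $\pi_1(M)\to\pi_1(W)$.
\end{enumerate}
\end{lem}

\begin{proof}
Let $X$ be given by Theorem~\ref{thm:filling}, and let $F$ be a non-empty finite set of interior points containing the singularities. By~\cite[\S2]{PP}, there is a strictly plurisubharmonic function $\phi$ on $X$ with the following properties: $M$ is its top level, which is regular; its minimum is attained exactly on $F$; and near each point of $F$ it is a squared distance function. Put $W:=\{\phi\geq\epsilon\}$ for small $\epsilon>0$, and perturb $\phi$ in the interior of $W$ to a Morse function, still strictly plurisubharmonic.

The critical points of $\phi$ have index at most $n$~\cite{AF}, which gives (a). Those of $-\phi$ have index at least $n\geq3$. Thus $W$ is obtained from $M\times[0,1]$ by attaching handles of index at least three, which gives connectedness and (b).
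\end{proof}

\subsection{Branched CR structures}
\label{subsec:branched}

For an integer $d\geq1$, consider the hypersurface
$$
\Sigma_d:=\left\{(z,w)\in\CC^{n-1}\times\CC \ \middle|\ \Im w=|z_1|^{2d}+|z_2|^2+\dots+|z_{n-1}|^2\right\}.
$$
Then $\Sigma_1$ is the Heisenberg model of the sphere minus a point, and the holomorphic map
$$
F_d(z,w):=(z_1^d,z_2,\dots,z_{n-1},w)
$$
restricts to a branched covering $\Sigma_d\to\Sigma_1$. A \emph{branched spherical CR structure} on $M$ is an atlas of smooth charts $u_j:U_j\to\Sigma_{d_j}$ such that the maps $F_{d_j}\circ u_j$ locally differ by elements of $\PU(n,1)$. Its \emph{branch locus} is the set where these maps are not locally injective. For $n=2$, this is the local model used in~\cite{Casella}.

\begin{lem}
\label{lem:branched}
A closed manifold with a branched spherical CR structure admits a CR structure.
\end{lem}

\begin{proof}
We first check that the transition maps $u_j\circ u_i^{-1}$ extend locally to biholomorphisms. This is clear off the branch locus. At a branch point, comparing local degrees gives $d_i=d_j=:d\geq2$. Let $g\in\PU(n,1)$ satisfy $F_d\circ u_j=g\circ F_d\circ u_i$ near that point, and write $g=(g_1,\dots,g_n)$. The function $g_1$ vanishes on a real hypersurface of the hyperplane $\{z_1=0\}$, hence on the hyperplane. So $g_1=z_1h$, with $h$ holomorphic and locally non-vanishing. For each choice of root,
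$$
G:=\left(z_1\,(h\circ F_d)^{1/d},\ g_2\circ F_d,\ \dots,\ g_n\circ F_d\right)
$$
is a local biholomorphism with $F_d\circ G=g\circ F_d$. The complement of the branch locus in a small ball is connected. By uniqueness of lifts, $u_j\circ u_i^{-1}$ agrees with one of these $d$ maps.

Therefore the charts give $M$ a real analytic structure of Cauchy-Riemann type, possibly with degenerate Levi form. By~\cite{AndreottiFredricks}, it is realised by a hypersurface in a complex manifold, on which the charts extend holomorphically. From the equation of $\Sigma_d$ we see that $M$ has a defining function $\rho$ with positive semidefinite Levi form. Its non-zero null vectors are the multiples of $\partial/\partial z_1$ at points of the branch locus $\beta$.

Cover $\beta$ by finitely many extended charts with $d_j\geq2$, and let $z_1^{(j)}$ be their first coordinates. Choose smooth functions $\eta_j\geq0$ supported in these charts, with $\sum\eta_j>0$ on $\beta$, and set $\chi:=\sum\eta_j|z_1^{(j)}|^2$. Both $\chi$ and $d\chi$ vanish on $\beta$, and every null vector $v\neq0$ satisfies
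$$
\partial\overline\partial\chi(v,\overline v)=\sum_j\eta_j\,|dz_1^{(j)}(v)|^2>0 .
$$
For small $t$, the hypersurface $M_t:=\{\rho+t\chi=0\}$ is diffeomorphic to $M$ and tangent to it along $\beta$. Identify the bundles of unit complex tangent vectors of $M$ and $M_t$, smoothly in $t$ and by the identity over $\beta$. The Levi form of $\rho+t\chi$ on $M_t$ becomes a smooth family of functions $\lambda_t$ on a fixed compact manifold. We have $\lambda_0\geq0$, and $\partial_t\lambda_t|_{t=0}>0$ on the zero set of $\lambda_0$. By compactness, $\lambda_t>0$ everywhere for small $t>0$. Hence $M_t$ is strictly pseudoconvex.
\end{proof}

\section{Links of isolated singularities}
\label{sec:links}

Throughout this section $L$, $N$ and $E$ are as in \S\ref{subsec:resolutions}, and $n\geq2$.

\subsection{Tubes}
\label{subsec:tubes}

Let $Z$ be a compact smooth manifold of dimension $k+1$. A compact subset $D$ of its interior has \emph{normal crossings} if it is locally diffeomorphic to $\{z_1\cdots z_j=0\}\subset\CC^j\times\RR^{k+1-2j}$, with $j$ depending on the point. Each point of $D$ then has arbitrarily small neighbourhoods $V$ such that $V\setminus D$ is connected, with fundamental group $\ZZ^j$.

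\begin{lem}
\label{lem:stars}
There are an open neighbourhood $T$ of $D$, a map $g:T\to D$, and a finite open cover $\{S_v\}$ of $D$ of multiplicity at most $k$, such that each set $g^{-1}(S_v)\setminus D$ is connected and has finitely generated abelian fundamental group.
\end{lem}

\begin{proof}
The pair $(Z,D)$ is Whitney stratified, so $Z$ has a triangulation in which $D$ is a subcomplex~\cite{Goresky}. After subdividing, we may assume that a simplex with all vertices in $D$ lies in $D$, and that no simplex meets both $D$ and $\partial Z$. For each vertex $v$ of $D$, let $\St(v)$ and $S_v$ be its open stars in $Z$ and in $D$. Since $\dim D\leq k-1$, the cover $\{S_v\}$ has multiplicity at most $k$.

Let $T$ be the union of the sets $\St(v)$. Define $g$ by deleting the barycentric coordinates of the vertices not in $D$, and rescaling the others. Then $g^{-1}(S_v)=\St(v)$. This set is a cone with apex $v$, and its intersection with $D$ is a subcone. Choose a neighbourhood $V\subset\St(v)$ of $v$ as above. Scaling towards $v$ is a homotopy within $\St(v)\setminus D$, from the identity to a map into $V\setminus D$. Hence $\St(v)\setminus D$ is connected, and its fundamental group is a quotient of $\pi_1(V\setminus D)=\ZZ^j$.
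\end{proof}

\begin{lem}
\label{lem:link_norm}
Every class in $H_k(L;\RR)$ with $k\geq n$ has zero Gromov norm.
\end{lem}

\begin{proof}
Classes of zero norm form a linear subspace, so it suffices to treat a non-zero multiple of each rational class $\alpha$. By Theorem~\ref{thm:GM}, $\alpha$ is the boundary of a class in $H_{k+1}(N,L;\QQ)$. By Thom's theorem~\cite{Thom}, after passing to a multiple, that class is the image of the fundamental class under a smooth map
$$
f:(Z,\partial Z)\to(N,L),
$$
where $Z$ is a compact oriented $(k+1)$--manifold. Thus $\alpha=f_*[\partial Z]$. Perturb $f$ away from $\partial Z$ so that it is transverse to every intersection of components of $E$. Then $D:=f^{-1}(E)$ has normal crossings. Let $T$ be given by Lemma~\ref{lem:stars}.

The fundamental class of $Z$ defines an element of $H_{k+1}(Z,Z\setminus D)$, whose boundary in $H_k(Z\setminus D)$ is $[\partial Z]$. By excision, this element comes from $H_{k+1}(T,T\setminus D)$. Therefore $[\partial Z]$ is homologous in $Z\setminus D$ to a class $\theta\in H_k(T\setminus D)$.

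The sets $g^{-1}(S_v)\setminus D$ form an abelian open cover of $T\setminus D$ of multiplicity at most $k$. So $\|\theta\|=0$ by Lemma~\ref{lem:gromov}(b). Finally, $\alpha$ is the image of $\theta$ under the composition of $f:T\setminus D\to N\setminus E$ with the retraction $N\setminus E\to L$. Hence $\|\alpha\|=0$.
\end{proof}

We call a map $q:Y\to K$ \emph{locally abelian} if every point of $K$ has an open neighbourhood whose preimage is abelian in $Y$.

\begin{lem}
\label{lem:link_map}
There is a locally abelian map $L\to E$.
\end{lem}

\begin{proof}
Apply Lemma~\ref{lem:stars} to $(Z,D)=(N,E)$. For small $\delta$, the level $L\times\{\delta\}$ of $N\setminus E$ lies in $T$. Restrict $g$ to this level. The preimage of $S_v$ lies in $g^{-1}(S_v)\setminus E$, so it is abelian in $N\setminus E$. The inclusion of the level into $N\setminus E$ is a homotopy equivalence, and the Lemma follows.
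\end{proof}

\subsection{Meridians}
\label{subsec:meridians}

\begin{lem}
\label{lem:meridians}
If $\pi_1(L)$ acts by semisimple isometries on a complete $\CAT(0)$ space, then every meridian has a fixed point.
\end{lem}

\begin{proof}
We begin by cutting down to a complex surface. Recall that $N\subset B\times\CP^m$. Let $H\subset\CP^m$ be a general linear subspace of codimension $n-2$, and put
$$
S:=N\cap(B\times H),\qquad C:=S\cap E .
$$
By Bertini's theorem, $S$ is a smooth surface, transverse to all intersections of components of $E$. So $C$ is a compact curve with smooth components $C_a$ and normal crossings. A meridian of $C_a$ in $S$ is a meridian of the component of $E$ containing $C_a$. Each $E_i$ is a projective variety of dimension $n-1$, hence it meets $H$ and contains some $C_a$. It is therefore enough to prove that the translation lengths $\ell_a\geq0$ of the meridians of the curves $C_a$ all vanish.

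The proper map $\varpi|_S$ contracts $C$ to a point and is an embedding on $S\setminus C$. Hence the intersection matrix $(C_a\cdot C_b)$ is negative definite~\cite{Mumford,Grauert}.

Fix $a$. Remove from $C_a$ a small open disc around each point $x$ where it crosses another component. Let $P\subset S\setminus C$ be the normal circle bundle of $C_a$ over what remains. The bundle is oriented, so its fibre $\gamma_a$ is central in $\pi_1(P)$. The boundary torus of $P$ at $x$ contains a meridian $\gamma_x$ of the other branch through $x$. Since the normal bundle of $C_a$ has degree $C_a\cdot C_a$, we have the relation (cf.~\cite{Mumford})
\begin{equation}
\label{eq:mumford}
(C_a\cdot C_a)\,\gamma_a+\sum_x\gamma_x=0\qquad\text{in }H_1(P;\ZZ).
\end{equation}
The group $\pi_1(P)$ acts on the $\CAT(0)$ space through $\pi_1(N\setminus E)=\pi_1(L)$. Let $\tau:\pi_1(P)\to\RR$ be given by Lemma~\ref{lem:central} for the central element $\gamma_a$. Then $\tau(\gamma_a)=\ell_a$, while $|\tau(\gamma_x)|\leq\ell_b$ if $x\in C_a\cap C_b$. Applying $\tau$ to~\eqref{eq:mumford} gives
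$$
-(C_a\cdot C_a)\,\ell_a=\sum_x\tau(\gamma_x)\leq\sum_{b\neq a}(C_a\cdot C_b)\,\ell_b .
$$
Multiply by $\ell_a$ and sum over $a$, to obtain
$$
\sum_{a,b}(C_a\cdot C_b)\,\ell_a\ell_b\geq0 .
$$
Negative definiteness forces $\ell_a=0$ for all $a$. A semisimple isometry with zero translation length has a fixed point.
\end{proof}

\section{CR structures on closed manifolds}
\label{sec:closed}

\subsection{Circle bundles}
\label{subsec:circle_bundles}

The mechanism is easiest to see in the following example. Let $V$ be a projective manifold of dimension $n-1\geq2$, and let $M$ be the unit circle bundle of a negative line bundle on $V$. This CR manifold is the link of the cone obtained by contracting the zero section. The resolution $N$ is the disc bundle, the divisor $E$ is $V$, and the meridian is the fibre.

By the Gysin sequence and the hard Lefschetz theorem, every class in $H_k(M;\QQ)$ with $k\geq n$ is the preimage of a $(k-1)$--cycle of $V$. It is swept out by circles, which explains why its norm vanishes.

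The Euler class is not torsion, so every homomorphism $\pi_1(M)\to\RR$ kills the fibre. By Lemma~\ref{lem:central}, the fibre has a fixed point in every semisimple $\CAT(0)$ action. Thus a map from $M$ to a closed nonpositively curved manifold kills the fibre, and extends over the disc bundle, where the classes above are boundaries.

Notice that $M$ is aspherical whenever $V$ is. So the fundamental class of a CR manifold can be non-zero in the homology of its fundamental group, and the curvature hypothesis is needed.

\subsection{General case}
\label{subsec:general_case}

\begin{thm}
\label{thm:main}
Let $M$ be a closed connected CR manifold of dimension $2n-1\geq5$.
\begin{enumerate}[label=\textnormal{(\arabic*)}]
\item Every class in $H_k(M;\RR)$ with $k>n$ has zero Gromov norm.
\item Let $\Lambda$ be a torsion-free group acting properly by semisimple isometries on a complete $\CAT(0)$ space. Then every map $f:M\to K(\Lambda,1)$ extends over a compact complex manifold bounded by $M$, and $f_*$ is zero on $H_k(M;\QQ)$ for $k>n$.
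\item $M$ has an abelian open cover of multiplicity at most $2n-1$.
\end{enumerate}
\end{thm}

\begin{proof}
Let $W$ and $L=L_1\sqcup\dots\sqcup L_s$ be given by Lemma~\ref{lem:cobordism}, and let $N_i$ be a resolution with boundary $L_i$. By Lemma~\ref{lem:cobordism}(a), $H_k(W,L)=0$ for $k>n$, with any coefficients. So every class $\alpha\in H_k(M)$ of such a degree is homologous in $W$ to a sum $\alpha_1+\dots+\alpha_s$, with $\alpha_i\in H_k(L_i)$.

\textbf{The Gromov norm.} By Lemma~\ref{lem:cobordism}(b) and Lemma~\ref{lem:gromov}(a), the class $\alpha$ has the same norm in $M$ as in $W$. The latter is at most the sum of the norms of the classes $\alpha_i$ in $L_i$, and these vanish by Lemma~\ref{lem:link_norm}. This proves (1).

\textbf{Nonpositively curved targets.} Since $\pi_1(M)\cong\pi_1(W)$ and the target is aspherical, $f$ extends over $W$. This gives homomorphisms $\pi_1(L_i)\to\Lambda$. By Lemma~\ref{lem:meridians}, the image of each meridian fixes a point. The action of $\Lambda$ is proper, so that image has finite order, and hence is trivial. Therefore each homomorphism factors through $\pi_1(N_i)$, and $f$ extends over
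$$
W\cup N_1\cup\dots\cup N_s .
$$
This is a resolution of the Stein filling of $M$, so it is a compact complex manifold with boundary $M$. By Theorem~\ref{thm:GM}, each rational class $\alpha_i$ vanishes in $N_i$. Hence $f_*\alpha=0$, which proves (2).

\textbf{The abelian cover.} By Lemma~\ref{lem:link_map}, there is a locally abelian map from $L$ to a compact polyhedron of dimension $2n-2$. We claim that such a map can be extended over cells of small dimension, at the price of enlarging the target.

Let $q:Y\to K$ be locally abelian, with $K$ compact metrisable of covering dimension at most $2n-2$. Let $\psi:\SS^{j-1}\to Y$ be an attaching map, with $j\leq2n-2$. Put
$$
Y':=Y\cup_\psi e^j,\qquad K':=K\cup_{q\psi}e^j,
$$
and extend $q$ to $q':Y'\to K'$ by the identity of the cell. The space $K'$ is again compact metrisable, of covering dimension at most $2n-2$. A point of the open cell has a neighbourhood whose preimage is a ball. A point of $K$ has an open neighbourhood $U\subset K$ with $q^{-1}(U)$ abelian in $Y$. Add to $U$ the radial collar over $(q\psi)^{-1}(U)$ in the cell. The result is open in $K'$, and its preimage deformation retracts onto $q^{-1}(U)$, so it is abelian in $Y'$. Thus $q'$ is locally abelian, as claimed.

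Since $n\leq2n-2$, Lemma~\ref{lem:cobordism}(a) and the claim provide a homotopy equivalence $W\to W'$ and a locally abelian map $q:W'\to K$, with $\dim K\leq2n-2$. The open sets of $K$ with abelian preimage cover $K$, and this cover has a finite open refinement of multiplicity at most $2n-1$. Pull the refinement back along $M\to W\to W'\to K$. The map $M\to W'$ induces an isomorphism of fundamental groups, so the resulting cover of $M$ is abelian. This proves (3).
\end{proof}

Together with Lemma~\ref{lem:branched}, this proves assertions (1), (2) and (3) of Theorem~\ref{thm:intro}. Its remaining statements are proved in the next section.

\section{Properties of CR manifolds}
\label{sec:properties}

By Lemma~\ref{lem:branched}, every restriction in this section also holds for branched spherical structures.

\subsection{Excluded manifolds}
\label{subsec:excluded}

\begin{cor}
\label{cor:excluded}
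A closed connected CR manifold $M$ of dimension at least five has zero simplicial volume. Moreover, $M$ has no map of non-zero degree to a closed oriented manifold $Q$ of any of the following kinds:
\begin{enumerate}[label=\textnormal{(\alph*)}]
\item $Q$ has positive simplicial volume;
\item $Q$ is nonpositively curved;
\item $Q$ is aspherical, and $\pi_1(Q)$ is a $\CAT(0)$ group or a word hyperbolic group.
\end{enumerate}
\end{cor}

\begin{proof}
Take $k=2n-1$ in Theorem~\ref{thm:main}. Assertion (1) gives the first statement and (a). A proper cocompact action is semisimple~\cite[II.6.10]{BH}, so (2) gives (b) and the $\CAT(0)$ case of (c). A closed oriented aspherical manifold of dimension at least two with word hyperbolic fundamental group has positive simplicial volume~\cite{Mineyev}, so the other case follows from (a).
\end{proof}

In particular, in dimension at least five there is no CR structure on a closed hyperbolic manifold, on a closed locally symmetric space of non-compact type, or on any closed manifold having one of these as a connected summand. None of them is the manifold at infinity of a complex hyperbolic manifold, so the closed examples of Schwartz~\cite{Schwartz03} have no analogue in higher dimensions.

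The abelian cover controls two invariants that are not known to be determined by the vanishing of simplicial volume. Let $Y$ be a closed connected smooth $d$--manifold with an open cover of multiplicity at most $d$. If the images in $\pi_1(Y)$ of the fundamental groups of its members have polynomial growth, then $Y$ has zero minimal volume entropy, by a theorem of Babenko and Sabourau~\cite{BabenkoSabourau}. If these images are amenable and $Y$ is aspherical, then all $L^2$--Betti numbers of $Y$ vanish, by a theorem of Sauer~\cite{Sauer}. Theorem~\ref{thm:main}(3) therefore gives the following.

\begin{cor}
\label{cor:entropy}
A closed connected CR manifold of dimension at least five has zero minimal volume entropy. If it is aspherical, then all its $L^2$--Betti numbers vanish, so it satisfies the Singer conjecture.
\end{cor}

\subsection{Sharpness}
\label{subsec:sharpness}

For products with spheres, the obstruction gives the exact answer.

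\begin{cor}
\label{cor:products}
Let $Q$ be a closed connected stably parallelisable $k$--manifold, which is nonpositively curved or has positive simplicial volume. Let $l\geq1$ be such that $k+l$ is odd and at least five. Then $Q\times\SS^l$ admits a CR structure if and only if $l\geq k-1$.
\end{cor}

\begin{proof}
Write $k+l=2n-1$, so that $l\geq k-1$ is equivalent to $k\leq n$. The class of $Q\times\{\mathrm{point}\}$ projects to the fundamental class of $Q$. If $k>n$, this is incompatible with Theorem~\ref{thm:main}(1) or (2).

If $k\leq n$, then $Q\times D^{l+1}$ is a parallelisable manifold of dimension $2n\geq6$, with a handle decomposition of index at most $n$. By Eliashberg's theorem~\cite{Eliashberg}, it is a Stein domain. Hence its boundary is a CR manifold.
\end{proof}

There are stably parallelisable closed hyperbolic manifolds in every dimension~\cite{Sullivan}. If $Q$ is one of dimension $n\geq3$, then $Q\times\SS^{n-1}$ is a CR manifold. It has a class of degree $n$ with positive norm, which survives under the projection to $Q$. This completes the proof of Theorem~\ref{thm:intro}.

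\begin{rem}
Semisimplicity cannot be dropped from Theorem~\ref{thm:main}(2). A Heisenberg nilmanifold is an aspherical spherical CR manifold, and its fundamental group acts properly on complex hyperbolic space, by parabolic isometries.
\end{rem}

\begin{rem}
The results of \S\ref{sec:links} hold for $n=2$, and the closed hyperbolic manifolds of Schwartz do bound complex surfaces. The step that fails for them is Lemma~\ref{lem:cobordism}(b). When $n=2$, the dual handles may have index two, and the map $\pi_1(M)\to\pi_1(W)$ is only surjective.
\end{rem}

\begin{thebibliography}{99}

\bibitem{AF} A.~Andreotti and T.~Frankel, \emph{The Lefschetz theorem on hyperplane sections}, Ann. of Math. 69 (1959), 713--717.

\bibitem{AndreottiFredricks} A.~Andreotti and G.~A.~Fredricks, \emph{Embeddability of real analytic Cauchy-Riemann manifolds}, Ann. Scuola Norm. Sup. Pisa (4) 6 (1979), 285--304.

\bibitem{BabenkoSabourau} I.~Babenko and S.~Sabourau, \emph{Minimal volume entropy and fiber growth}, arXiv:2102.04551.

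\bibitem{BelegradekHruska} I.~Belegradek and G.~C.~Hruska, \emph{Hyperplane arrangements in negatively curved manifolds and relative hyperbolicity}, Groups Geom. Dyn. 7 (2013), 13--38.

\bibitem{BEM} M.~S.~Borman, Y.~Eliashberg and E.~Murphy, \emph{Existence and classification of overtwisted contact structures in all dimensions}, Acta Math. 215 (2015), 281--361.

\bibitem{BdM} L.~Boutet de Monvel, \emph{Int\'egration des \'equations de Cauchy-Riemann induites formelles}, S\'eminaire Goulaouic--Lions--Schwartz 1974--1975, Exp.~9.

\bibitem{BCS} J.~Bowden, D.~Crowley and A.~I.~Stipsicz, \emph{The topology of Stein fillable manifolds in high dimensions I}, Proc. Lond. Math. Soc. 109 (2014), 1363--1401.

\bibitem{Bridson} M.~R.~Bridson, \emph{Semisimple actions of mapping class groups on CAT(0) spaces}, London Math. Soc. Lecture Note Ser. 368 (2010), 1--14.

\bibitem{BH} M.~R.~Bridson and A.~Haefliger, \emph{Metric spaces of non-positive curvature}, Springer, 1999.

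\bibitem{Bungart} L.~Bungart, \emph{Vanishing cup products on pseudoconvex CR manifolds}, Contemp. Math. 137 (1992), 105--111.

\bibitem{BurnsShnider} D.~Burns and S.~Shnider, \emph{Spherical hypersurfaces in complex manifolds}, Invent. Math. 33 (1976), 223--246.

\bibitem{BuyaloSvetlov} S.~Buyalo and P.~Svetlov, \emph{Topological and geometric properties of graph-manifolds}, St. Petersburg Math. J. 16 (2005), 297--340.

\bibitem{Casella} A.~Casella, \emph{Branched Cauchy-Riemann structures on once-punctured torus bundles}, arXiv:1902.03662.

\bibitem{DerauxFalbel} M.~Deraux and E.~Falbel, \emph{Complex hyperbolic geometry of the figure-eight knot}, Geom. Topol. 19 (2015), 237--293.

\bibitem{DurfeeHain} A.~H.~Durfee and R.~M.~Hain, \emph{Mixed Hodge structures on the homotopy of links}, Math. Ann. 280 (1988), 69--83.

\bibitem{Eliashberg} Y.~Eliashberg, \emph{Topological characterization of Stein manifolds of dimension $>2$}, Internat. J. Math. 1 (1990), 29--46.

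\bibitem{Falbel} E.~Falbel, \emph{A spherical CR structure on the complement of the figure eight knot with discrete holonomy}, J. Differential Geom. 79 (2008), 69--110.

\bibitem{FalbelWang} E.~Falbel and J.~Wang, \emph{Branched spherical CR structures on the complement of the figure-eight knot}, Michigan Math. J. 63 (2014), 635--667.

\bibitem{Goldman} W.~M.~Goldman, \emph{Conformally flat manifolds with nilpotent holonomy and the uniformization problem for 3-manifolds}, Trans. Amer. Math. Soc. 278 (1983), 573--583.

\bibitem{Goresky} M.~Goresky, \emph{Triangulation of stratified objects}, Proc. Amer. Math. Soc. 72 (1978), 193--200.

\bibitem{GM} M.~Goresky and R.~MacPherson, \emph{On the topology of complex algebraic maps}, Lecture Notes in Math. 961 (1982), 119--129.

\bibitem{Grauert} H.~Grauert, \emph{\"Uber Modifikationen und exzeptionelle analytische Mengen}, Math. Ann. 146 (1962), 331--368.

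\bibitem{Gromov} M.~Gromov, \emph{Volume and bounded cohomology}, Publ. Math. IH\'ES 56 (1982), 5--99.

\bibitem{HL} F.~R.~Harvey and H.~B.~Lawson, \emph{On boundaries of complex analytic varieties I}, Ann. of Math. 102 (1975), 223--290.

\bibitem{Hironaka} H.~Hironaka, \emph{Resolution of singularities of an algebraic variety over a field of characteristic zero}, Ann. of Math. 79 (1964), 109--326.

\bibitem{Ivanov} N.~V.~Ivanov, \emph{Foundations of the theory of bounded cohomology}, J. Soviet Math. 37 (1987), 1090--1115.

\bibitem{KapovichLeeb} M.~Kapovich and B.~Leeb, \emph{Actions of discrete groups on nonpositively curved spaces}, Math. Ann. 306 (1996), 341--352.

\bibitem{MaXie} J.~Ma and B.~Xie, \emph{Spherical CR uniformizations of a sequence of hyperbolic 3-manifolds}, arXiv:2608.11571.

\bibitem{Mineyev} I.~Mineyev, \emph{Straightening and bounded cohomology of hyperbolic groups}, Geom. Funct. Anal. 11 (2001), 807--839.

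\bibitem{Mumford} D.~Mumford, \emph{The topology of normal singularities of an algebraic surface and a criterion for simplicity}, Publ. Math. IH\'ES 9 (1961), 5--22.

\bibitem{PP} P.~Popescu-Pampu, \emph{On the cohomology rings of holomorphically fillable manifolds}, Contemp. Math. 475 (2008), 169--188; arXiv:0712.3484.

\bibitem{Sauer} R.~Sauer, \emph{Amenable covers, volume and $L^2$-Betti numbers of aspherical manifolds}, J. Reine Angew. Math. 636 (2009), 47--92.

\bibitem{Schwartz03} R.~E.~Schwartz, \emph{Real hyperbolic on the outside, complex hyperbolic on the inside}, Invent. Math. 151 (2003), 221--295.

\bibitem{Schwartz07} R.~E.~Schwartz, \emph{Spherical CR geometry and Dehn surgery}, Ann. of Math. Stud. 165, Princeton University Press, 2007.

\bibitem{Sullivan} D.~Sullivan, \emph{Hyperbolic geometry and homeomorphisms}, in Geometric topology (Athens, Ga., 1977), Academic Press, 1979, 543--555.

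\bibitem{Takeuchi} Y.~Takeuchi, \emph{A constraint on Chern classes of strictly pseudoconvex CR manifolds}, SIGMA 16 (2020); arXiv:1808.02209.

\bibitem{Thom} R.~Thom, \emph{Quelques propri\'et\'es globales des vari\'et\'es diff\'erentiables}, Comment. Math. Helv. 28 (1954), 17--86.

\end{thebibliography}

\end{document}
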